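\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Het}[1]{H^{#1}_{\mathrm{\acute{e}t}}}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
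\DeclareMathOperator{\rk}{rk}

\title[A criterion for twisted K3 surfaces]{A N\'eron--Ogg--Shafarevich Criterion for Twisted K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Brauer class on a K3 surface with good reduction over a $p$-adic field need not extend to a smooth model, even after enlarging the field. We show that the twisted surface nevertheless has good reduction as a noncommutative variety. Up to a constant class, every Brauer class is represented by a smooth order, which is unique up to Morita equivalence, and whose special fiber is an Azumaya algebra on a Frobenius cover of the reduction. This holds for all $p$ and requires no extension of the ground field. We deduce a N\'eron--Ogg--Shafarevich criterion for twisted K3 surfaces, a sharp ramification bound for wild Brauer classes, and good reduction results for moduli spaces of twisted sheaves.
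\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over a Henselian discretely valued field $K$ of characteristic $0$, with ring of integers $\OO_K$ and perfect residue field $k$ of characteristic $p>0$.

\subsection{Good reduction of K3 surfaces}
A K3 surface $X$ over $K$ has \emph{good reduction} if it is the generic fiber of a smooth and proper algebraic space $\cX$ over $\OO_K$. We say that $X$ satisfies $(\star)$ if it has a Kulikov model after a finite extension of $K$.

Under $(\star)$, good reduction is understood by work of Matsumoto \cite{Mat15}, Liedtke--Matsumoto \cite{LM18}, and Chiarellotto--Lazda--Liedtke \cite{CLL19}. It is attained over an unramified extension exactly when $\Het{2}(X_{\Kb},\QQ_\ell)$ is unramified. It is attained over $K$ exactly when, in addition, this representation is isomorphic to the cohomology of the canonical reduction of $X$. Bragg and Yang \cite{BY23} have since proved cases of potential good reduction without $(\star)$. Their method combines Hecke orbits (see also \cite{DvH}) with moduli spaces of twisted sheaves.

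\subsection{Wild Brauer classes}
A \emph{twisted K3 surface} is a pair $(X,\alpha)$ with $\alpha\in\Br(X)$. Such pairs are the source of isogenies between K3 surfaces, and of many hyperk\"ahler varieties, so one would like a theory of good reduction for them.

If the order of $\alpha$ is prime to $p$, then $\alpha$ extends to $\cX$ after an unramified extension of $K$. This fails for classes of $p$-power order. They can be wildly ramified along the special fiber in the sense of Kato \cite{Kat89}, and remain so over every finite extension of $K$. Such classes were constructed by Bright--Newton \cite{BN23} and Ambrosi--Newton--Pagano \cite{ANP}. They are the reason that primes of good reduction can contribute to the Brauer--Manin obstruction. Thus, with the obvious definition of good reduction, there is no N\'eron--Ogg--Shafarevich criterion for twisted K3 surfaces.

\subsection{Smooth orders}
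The following example suggests a better definition. Let $q$ be a power of $p$, and let $\zeta\in\OO_K$ be a primitive $q$-th root of unity. The quantum torus
$$
\OO_K\langle u^{\pm1},v^{\pm1}\rangle/(uv-\zeta vu)
$$
has center $\OO_K[u^{\pm q},v^{\pm q}]$. Its generic fiber is an Azumaya algebra whose class is wildly ramified. Its special fiber is commutative, and is a \emph{smooth} purely inseparable cover of the special fiber of the center.

For a smooth surface $Y$ over $k$, let $\varphi:Y^{1/q}\to Y$ be the normalization of $Y$ in $k(Y)^{1/q}$. This is an iterated relative Frobenius morphism, of degree $q^2$. If $Y$ is a K3 surface, then so is $Y^{1/q}$.

\begin{Definition}
Let $\cX$ be a smooth model of $X$ with special fiber $Y$, and let $q=p^m$. A \emph{smooth order of level $m$} on $\cX$ is an $\OO_\cX$-algebra $\cA$, locally free of finite rank, such that
\begin{enumerate}
\item $\cA_K$ is an Azumaya algebra on $X$, and
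\item $\cA_k\cong\varphi_*\cB$ as $\OO_Y$-algebras, for an Azumaya algebra $\cB$ on $Y^{1/q}$.
\end{enumerate}
We say that $\cA$ \emph{represents} the class $[\cA_K]\in\Br(X)$. The pair $(X,\alpha)$ has \emph{good reduction} if $\alpha$ is represented by a smooth order on some smooth model of $X$.
\end{Definition}

The smooth orders of level $0$ are the Azumaya algebras on $\cX$. In any level, both fibers of $\cA$ are Azumaya algebras over K3 surfaces. Perfect $\cA$-modules therefore form a smooth and proper $\OO_K$-linear model of the twisted derived category $D^b(X,\alpha)$. Our main result says that such a model always exists.

\begin{Theorem}\label{thm: main}
Let $\cX$ be a smooth model of a K3 surface $X$ over $K$, and let $\alpha\in\Br(X)$.
\begin{enumerate}
\item There exists $\gamma\in\Br(K)$ such that $\alpha+\gamma$ is represented by a smooth order on $\cX$.
\item Any two smooth orders on $\cX$ that represent the same class are Morita equivalent.
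\end{enumerate}
\end{Theorem}

There is no hypothesis on $p$, on the order of $\alpha$, on the degree of $X$, or on the height of $Y$. The class $\gamma$ cannot be omitted, as ramified constant classes show, but it vanishes over an unramified extension of $K$.

The level of the order depends only on $\alpha$, and we call it the \emph{level of $\alpha$}. It does not change under finite extensions of $K$. By (2), the pair $(X,\alpha+\gamma)$ has a well-defined reduction $(Y^{1/q},[\cB])$. This is again a twisted K3 surface, but in positive level its underlying surface is a Frobenius cover of $Y$.

\subsection{A N\'eron--Ogg--Shafarevich criterion}
Together with \cite{CLL19}, we obtain the following.

\begin{Theorem}\label{thm: NOS}
Let $(X,\alpha)$ be a twisted K3 surface over $K$ such that $X$ satisfies $(\star)$. Then the following are equivalent.
\begin{enumerate}
\item $(X,\alpha)$ has good reduction over a finite unramified extension of $K$.
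\item $\Het{2}(X_{\Kb},\QQ_\ell)$ is unramified for one, or equivalently all, $\ell\neq p$.
\item $\Het{2}(X_{\Kb},\QQ_p)$ is crystalline.
\end{enumerate}
Suppose that these hold, and let $Y$ be the canonical reduction of $X$. Then $(X,\alpha+\gamma)$ has good reduction over $K$ for some $\gamma\in\Br(K)$ if and only if $\Het{2}(X_{\Kb},\QQ_\ell)\cong\Het{2}(Y_{\bar k},\QQ_\ell)$ as Galois modules.
\end{Theorem}

We do not remove Assumption $(\star)$. It is used only to produce a smooth model of the untwisted surface, and no other theorem of this article depends on it.

\subsection{A sharp ramification bound}
Since Theorem \ref{thm: main} holds over $K$ itself, it restricts the wild classes that can exist over a given field. Let $e$ be the absolute ramification index of $K$.

\begin{Theorem}\label{thm: bound}
Let $\cX$ be a smooth model of a K3 surface $X$ over $K$, and let $m\geq0$. If $e<p^m(p-1)$, then
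$$
p^m\Br(X)\,\subseteq\,\Br(\cX)+\Br(K).
$$
In particular, if $k$ is finite, then $p^m\alpha$ is constant on $X(K)$ for every $\alpha\in\Br(X)$.
\end{Theorem}

The bound on $e$ is optimal for all $p$ and $m$, see Remark \ref{rem: sharp}. For $m=0$, the statement about $X(K)$ is the K3 case of \cite[Theorem D]{BN23}, which was refined by Pagano \cite{Pag}.

\subsection{Moduli spaces of twisted sheaves}
Noncommutative models also yield smooth models of ordinary varieties.

\begin{Theorem}\label{thm: moduli}
Assume that $K$ is complete and that $k$ is algebraically closed. Let $(X,\alpha)$ be a twisted K3 surface such that $X$ has potentially good reduction. Let $M$ be the moduli space of stable torsion-free $\alpha$-twisted sheaves with a given Mukai vector, for a polarization $H$ that lies on no wall. If $\dim M=2n\geq4$ and $n-1$ is square-free, then $M$ has potentially good reduction.
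\end{Theorem}

\subsection{Strategy of proof}
We construct the order at the generic point of $Y$, then along curves, and then at closed points.

At the generic point we need a reduced fiber theorem for central simple algebras, analogous to Epp's theorem \cite{Epp73}. We prove it by adapting the dimension count that is familiar from the Grauert--Remmert stability theorem \cite{BGR84}. Along curves we use that the canonical bundle is trivial. At closed points a maximal order may well be singular. We choose one that is not, using Yoshioka's existence theorem \cite{Yos06}, Langton's algorithm \cite{Lan75}, and a variant of Mukai's argument that rigid sheaves are locally free \cite{Muk87}.

These steps enlarge $K$. In Section \ref{sec: descent} we undo the extension, using that a K3 surface has no vector fields.

Algebras that are Azumaya over their centers and degenerate to Frobenius covers are well known from quantum groups at roots of unity, and from the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BeK08}. There one starts with a quantization and obtains a Brauer class. Theorem \ref{thm: main} goes in the other direction, and shows that every wild class on a K3 surface arises in this way.

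\section*{Notations and Conventions}

We use the following notations:
$$
\begin{array}{ll}
\pi & \mbox{a uniformizer of }\OO_K\\
\cX,\ Y & \mbox{a smooth model of the K3 surface }X\mbox{, and its special fiber}\\
\eta,\ \OO_\eta & \mbox{the generic point of }Y\mbox{, and the local ring of }\cX\mbox{ at }\eta\\
F & \mbox{the residue field }k(Y)\mbox{ of }\OO_\eta\\
\FF & \mbox{the fraction field of the completed strict Henselization of }\OO_\eta.
\end{array}
$$
Local statements on $\cX$ refer to the \'etale topology. Endomorphisms of a module act on the side opposite to the scalars, so that passing to an endomorphism algebra preserves Brauer classes.

\section{Generalities on orders}\label{sec: orders}

\subsection{Lattices}
The space $\cX$ is regular of dimension three, and $Y$ is an irreducible principal divisor. Hence $\Pic(\cX)=\Pic(X)$, and specialization identifies this group with a sublattice of $\Pic(Y)$.

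Reflexive extensions to $\cX$ of a vector bundle on $X$ correspond to $\OO_\eta$-lattices in its generic stalk. Such an extension is locally free outside finitely many closed points of $Y$, and its restriction to $Y$ is torsion-free.

\begin{Lemma}\label{lem: lattices}
Let $\Lambda$ be an order in a central simple algebra, over a discrete valuation ring with uniformizer $\pi$. Assume that $\Lambda/\pi$ is simple.
\begin{enumerate}
\item The lattices in $\Lambda[1/\pi]$ that are $\Lambda$-bimodules are the $\pi^j\Lambda$. In particular, $\Lambda$ is a maximal order.
\item If $M\neq0$ is a $\Lambda$-lattice, then $\End_\Lambda(M)/\pi=\End_{\Lambda/\pi}(M/\pi)$. This ring is simple and has the same center as $\Lambda/\pi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A two-sided ideal that is not contained in $\pi\Lambda$ surjects onto $\Lambda/\pi$, and so equals $\Lambda$. This proves (1). In (2), the module $M$ has no $\pi$-torsion and $M/\pi$ is projective over $\Lambda/\pi$. Thus $M$ is projective, and the claim follows.
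\end{proof}

\subsection{The center of the special fiber}
The next result explains why Frobenius covers appear.

\begin{Proposition}\label{prop: center}
Let $\Lambda$ be an $\OO_\eta$-order in a central simple $K(X)$-algebra $A$, such that $\Lambda/\pi$ is simple. Let $q$ be the index of $A\otimes\FF$. Then $q$ is a power of $p$, and the center of $\Lambda/\pi$ is $F^{1/q}$. Moreover,
$$
\Lambda\otimes\OO_\FF\,\cong\,\mathrm{M}_r(\Delta)\quad\mbox{ with }\quad\Delta/\pi\,=\,(F^{\rm sep})^{1/q}.
$$
\end{Proposition}

\begin{proof}
Put $\Lambda'=\Lambda\otimes\OO_\FF$. The ring $\Lambda'/\pi=(\Lambda/\pi)\otimes_FF^{\rm sep}$ is semisimple. If an idempotent $\epsilon\in\Lambda'$ lifts a central idempotent, then $\epsilon\Lambda'(1-\epsilon)$ and $(1-\epsilon)\Lambda'\epsilon$ vanish by Nakayama's lemma. So $\epsilon$ is central, and hence trivial. Thus $\Lambda'/\pi$ is simple.

Its center $Z$ is purely inseparable over $F^{\rm sep}$, and so is separably closed. Therefore $\Lambda'/\pi\cong\mathrm{M}_r(Z)$. Lifting matrix units gives $\Lambda'\cong\mathrm{M}_r(\Delta)$ with $\Delta/\pi=Z$. Then $\Delta[1/\pi]$ is a division algebra, so that $[Z:F^{\rm sep}]=q^2$ and $q$ is a power of $p$.

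Every element of $\Delta$ satisfies its reduced characteristic polynomial. Hence every element of $Z$ has degree at most $q$ over $F^{\rm sep}$, which means that $Z\subseteq(F^{\rm sep})^{1/q}$. Since $Y$ is a surface, the latter field also has degree $q^2$, so the two agree. The center of $\Lambda/\pi$ is thus a subfield of $F^{1/q}$ of degree $q^2$ over $F$, and so equals $F^{1/q}$.
\end{proof}

In particular, if a smooth order of level $m$ represents $\alpha+\gamma$, then $p^m$ is the index of $\alpha$ over $\FF$.

\subsection{Uniqueness}
The following implies Theorem \ref{thm: main}(2). Its proof is modelled on the freeness criterion of Auslander and Goldman \cite{AG60}.

\begin{Proposition}\label{prop: unique}
Let $\cA$ and $\cA'$ be smooth orders on $\cX$. Then every invertible $(\cA'_K,\cA_K)$-bimodule on which $\OO_X$ acts centrally extends to an invertible $(\cA',\cA)$-bimodule.
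\end{Proposition}

\begin{proof}
Choose a lattice at $\eta$ that is stable under both orders, and let $P$ be the corresponding reflexive bimodule. We check that $P$ is invertible over the strict Henselization $R$ of $\cX$ at a closed point. After lifting matrix units, we may replace $\cA$ and $\cA'$ by $R$-algebras $\Delta$ and $\Delta'$ whose reductions $S$ and $S'$ are commutative regular local rings of dimension two.

We have $\Delta'=\End_\Delta(P)$, because both are reflexive and they agree in codimension one by Lemma \ref{lem: lattices}(1). As $S'$ is commutative, Lemma \ref{lem: lattices}(2) shows that the torsion-free $S$-module $P/\pi$ has rank one. Thus $\End_S(P/\pi)=S$, and there is an exact sequence
$$
0\,\to\,S'\,\to\,S\,\to\,\Ext^1_\Delta(P,P)[\pi]\,\to\,0.
$$
The module $P$ is projective over $\Delta$ away from the closed point, so $\Ext^1_\Delta(P,P)$ has finite length. Since $S'$ and $S$ are free over $R/\pi$, it follows that $S'=S$, and hence that $\Ext^1_\Delta(P,P)=0$.

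Now $P/\pi$ has projective dimension at most one over $S$, so $P$ has a minimal resolution $0\to\Delta^a\to\Delta^{a+1}\to P\to0$. By minimality, $\Ext^1_\Delta(P,P)$ surjects onto $(P/P\,\mathrm{rad}\,\Delta)^a$. Therefore $a=0$, and $P\cong\Delta$.
\end{proof}

\section{A reduced fiber theorem for central simple algebras}\label{sec: epp}

In this section and the next, $K$ is complete and $k$ is algebraically closed.

\begin{Proposition}\label{prop: epp}
Let $A$ be a central simple $K(X)$-algebra. After replacing $K$ by a finite extension, $A$ contains an $\OO_\eta$-order $\Lambda$ such that $\Lambda/\pi$ is simple.
\end{Proposition}

\begin{proof}
Let $C$ be a maximal immediate extension of $\Kb$. It is algebraically closed and spherically complete. The local ring $\mathcal{V}$ of $\cX_{\OO_C}$ at $\eta$ is a valuation ring of $C(X)$, with residue field $F$ and the same value group as $C$. Choose $x,y\in\OO_\eta$ with algebraically independent residues, so that $\mathcal{V}$ induces the Gauss valuation on $C(x,y)$. Put $A_C=A\otimes C(X)$ and $N=\dim_{C(x,y)}A_C$.

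\emph{Step 1: a norm.} The completion of $A_C$ for the Gauss valuation is a product $\prod_i\mathrm{M}_{r_i}(D_i)$, where the $D_i$ are division algebras. The factors correspond to the extensions of this valuation to $C(X)$. The absolute value extends uniquely to each $D_i$, and we let $\|\cdot\|$ be the maximum over all matrix entries.

This is a submultiplicative norm with values in $|C|$. Its residue algebra $\bar A=\prod_i\mathrm{M}_{r_i}(\bar D_i)$ is semisimple, of some dimension $f\leq N$ over $k(x,y)$. We claim that $f=N$.

\emph{Step 2: counting sections.} Choose a coherent sheaf of algebras $\mathcal{R}\subset A_C$ on $\mathbb{P}^2_C$ with generic stalk $A_C$. Let $V_j\subset A_C$ be its space of sections with a pole of order at most $j$ along the line at infinity. Let $\bar V_j\subset\bar A$ be the image of the unit ball of $V_j$. Since $C$ is spherically complete, $V_j$ has an orthonormal basis \cite[\S2.4.4]{BGR84}. Therefore
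$$
\dim_k\bar V_j\,=\,\dim_CV_j\,=\,Nj^2/2+O(j).
$$

Let $a\in V_j$ with $\|a\|\leq1$. The $i$-th coefficient of its characteristic polynomial over $C(x,y)$ is a polynomial of degree at most $ij$. It has coefficients in $\OO_C$, because $a$ is power-bounded. Hence every homogeneous element of the graded ring $\bar R=\bigoplus_j\bar V_jt^j\subset\bar A[t]$ is integral over $S=k[t,xt,yt]$. Also, $\bigcup_j\bar V_j$ spans $\bar A$ over $k(x,y)$, since $A_C$ is dense in its completion.

Let $Z$ be the center of $\bar A$, and let $\tilde S$ be the integral closure of $S$ in $Z(t)$, which is a finite $S$-module. Choose finitely many homogeneous elements $b_i\in\bar R$ that span $\bar A(t)$ over $Z(t)$. The reduced trace $\mathrm{tr}:\bar A\to Z$ is non-degenerate and preserves integrality. So $a\mapsto(\mathrm{tr}(ab_i))_i$ embeds $\bar R$ into a finite sum of copies of $\tilde S$. Thus $\bar R$ is a finite graded $S$-module of rank $f$, and $\dim_k\bar V_j=fj^2/2+O(j)$. This proves the claim.

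\emph{Step 3: specialization.} Consider the factor of $\bar A$ that corresponds to $\mathcal{V}$. It is simple, and by the claim its dimension over $F$ is $\dim_{K(X)}A$. Lift a basis containing $1$ to $A_C$. We obtain an orthonormal basis of $A_C$ over $C(X)$, whose $\mathcal{V}$-span is an order with simple reduction.

The structure constants of this basis lie in $\mathcal{V}$, and the matrix relating it to a fixed basis of $A$ is invertible over $\mathcal{V}[1/\pi]$. These data descend to the local ring of $\cX_B$ at $\eta$, for a finitely generated $\OO_K$-subalgebra $B\subset\OO_C$. As $B$ is flat over $\OO_K$, the residue map $B\to k$ lifts to a map $B\to\OO_L$ for a finite extension $L/K$. Specializing along this map gives the desired order.
\end{proof}

\section{Potential good reduction}\label{sec: potential}

Fix an ample class $H_0$ on $Y$. For a torsion-free sheaf $E$ on $Y$, or on $X$, put $\mu(E)=c_1(E)\cdot H_0/\rk E$. For modules over an algebra, ranks and slopes are those of the underlying sheaves, and semistability is tested on submodules.

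\subsection{Codimension one}

\begin{Proposition}\label{prop: codim one}
Let $\cA$ be a reflexive $\OO_\cX$-algebra such that $\cA_K$ is Azumaya and $\cA_\eta/\pi$ is simple with center $F^{1/q}$. Then $\cA_k^{\vee\vee}=\varphi_*\cB$ for an Azumaya algebra $\cB$ on $Y^{1/q}$.
\end{Proposition}

\begin{proof}
Let $\cB$ be the double dual of the $\OO_{Y^{1/q}}$-algebra generated by $\cA_k$ inside $\cA_\eta/\pi$. This is a locally free order on $Y^{1/q}$, and the reduced trace form gives an injection $\cB\to\cB^\vee$. Both $Y$ and $Y^{1/q}$ have trivial canonical bundle, so duality for $\varphi$ gives $\varphi_*(\cB^\vee)\cong(\varphi_*\cB)^\vee$. We obtain injections
$$
\cA_k^{\vee\vee}\,\to\,\varphi_*\cB\,\to\,(\varphi_*\cB)^\vee\,\to\,\cA_k^\vee
$$
of vector bundles of the same rank on $Y$. Since $\cA_K$ is self-dual, we have $c_1(\cA_k)=0$. So all three maps are isomorphisms.

Thus the reduced trace form of $\cB$ is unimodular. The reduced trace vanishes on the radical of each geometric fiber of $\cB$, so these fibers are semisimple. Hence $\cB$ is Azumaya.
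\end{proof}

It remains to find such an $\cA$ for which $\cA_k$ is already reflexive.

\subsection{Twisted bundles of large rank}
Let $A$ be an Azumaya algebra on $X$. Enlarging $K$, we assume that $\Pic(X)=\Pic(X_{\Kb})$. By Proposition \ref{prop: epp}, we may also assume that $A$ extends to a reflexive algebra $\Lambda$ on $\cX$ with $\Lambda_\eta/\pi$ simple. Let $F^{1/q}$ be its center. Further extensions of $K$ do not change $\Lambda_k$.

Let $H'\in\Pic(X)_\QQ$ be the orthogonal projection of $H_0$. It is positive on curves, and $H'^2\geq H_0^2>0$ by the Hodge index theorem. So $H'$ is ample, and on $X$ the function $\mu$ is the slope with respect to $H'$.

\begin{Lemma}\label{lem: supply}
There exist positive integers $N$, $\delta$, $c_0$ with the following property. For every $r\geq1$, after a finite extension of $K$, there is a locally free and slope semistable $A$-module $E$ such that
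$$
\mu(E)=-\delta/r,\qquad\rk\cEnd_A(E)=(Nr)^2,\qquad\chi(\cEnd_A(E))\geq-c_0.
$$
\end{Lemma}

\begin{proof}
By the Lefschetz principle we may work over $\mathbb{C}$, where we use the twisted Mukai lattice of \cite{HS05}. Every integral Hodge class in this lattice that has positive rank and positive square is the Mukai vector of a semistable twisted sheaf, for any given polarization. This is due to Yoshioka \cite[Theorem 3.16]{Yos06}, see also \cite[Theorem 6.2]{BM14}.

Write $A=\cEnd(V)$ for a twisted bundle $V$ with Mukai vector $(n,nb,*)$. Let $h$ be a positive multiple of $H'$ that is integral, and put $N=2n^2$. Then
$$
v_r\,=\,N\exp(b)\cdot(r,h,0)\,=\,N\,(r,\ rb+h,\ rb^2/2+b\cdot h)
$$
is an integral Hodge class with $v_r^2=N^2h^2$. Let $G$ be the double dual of an $H'$-semistable twisted sheaf with Mukai vector $v_r$. Then $G$ is slope semistable of rank $Nr$, and $\chi(\cEnd(G))\geq-N^2h^2$. The $A$-module $E=V\otimes G^\vee$ has $c_1(E)/\rk E=-h/r$. So we may take $\delta=h\cdot H_0$ and $c_0=N^2h^2$.
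\end{proof}

The next lemma is Langton's theorem \cite{Lan75}. We recall the argument, following \cite[Theorem 2.B.1]{HL10}, because $H_0$ need not lift to $\cX$.

\begin{Lemma}\label{lem: langton}
A locally free and slope semistable $A$-module $E$ extends to a reflexive $\Lambda$-module $\cE$ such that $\cE_k$ is a slope semistable $\Lambda_k$-module.
\end{Lemma}

\begin{proof}
Suppose not, and start with any reflexive extension $\cE^0$. Let $B^i\subset\cE^i_k$ be the maximal destabilizing submodule, let $G^i$ be the quotient, and put $\cE^{i+1}=\ker(\cE^i\to G^i)$. This is again reflexive, and there is an exact sequence
$$
0\,\to\,G^i\,\to\,\cE^{i+1}_k\,\to\,B^i\,\to\,0.
$$
The pairs $(\mu(B^i),\rk B^i)$ are lexicographically non-increasing, and two consecutive pairs agree only if $B^{i+1}\cap G^i=0$. The slopes have bounded denominators and exceed $\mu(E)$, so the pairs are eventually constant. From then on, the maps $G^i\to G^{i+1}$ are injections between sheaves of equal rank and slope. They form an ascending chain in a fixed double dual, so we may assume that all of them are isomorphisms.

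These maps are induced by multiplication by $\pi$. Hence the $\cE^0/\cE^i$ form a compatible system of modules that are flat over $\OO_K/\pi^i$. By the existence theorem \cite[V.6.3]{Knu71}, they come from a flat quotient $\mathcal{Q}$ of $\cE^0$ with $\mathcal{Q}_k=G^0$. Then $\mu(\mathcal{Q}_K)<\mu(E)$, a contradiction.
\end{proof}

\subsection{Codimension two}

\begin{Proposition}\label{prop: potential}
After a finite extension of $K$, the class $[A]$ is represented by a smooth order.
\end{Proposition}

\begin{proof}
For $r\geq1$, take $E$ and $\cE$ as in the two lemmas, and put $\cA=\cEnd_\Lambda(\cE)$. By Lemma \ref{lem: lattices}(2) and Proposition \ref{prop: codim one}, $\cA_k$ is a subalgebra of finite colength in $\varphi_*\cB$, where $\cB$ is an Azumaya algebra of degree $s=Nr/q$ on $Y^{1/q}$.

We first bound this colength independently of $r$. The semistable module $\cE_k^{\vee\vee}$ has slope $-\delta/r$ and rank $nNr$, where $n$ is the degree of $A$. Each of its Jordan--H\"older factors has non-zero integral degree, and hence rank at least $r/\delta$. So there are at most $t=nN\delta$ factors, and the endomorphism algebra of $\cE_k^{\vee\vee}$ has dimension at most $t^2$. Since $\varphi_*\cB$ acts faithfully on this module, $h^0(\cB)\leq t^2$. Serre duality gives $\chi(\cB)\leq2t^2$. Therefore
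$$
\dim_k(\varphi_*\cB/\cA_k)\,=\,\chi(\cB)-\chi(\cA_K)\,\leq\,2t^2+c_0\,=:\,c.
$$

Now choose $r$ so large that $s-1>c$. The completion $R$ of $\cA_k$ at a closed point is a subalgebra of $\mathrm{M}_s(k[[u,v]])$ of codimension at most $c$. By Burnside's theorem, a proper subalgebra of $\mathrm{M}_s(k)$ preserves a non-trivial subspace, and so has codimension at least $s-1$. Thus $R$ surjects onto $\mathrm{M}_s(k)$.

The kernel lies in the radical of $R$, so $R$ contains a full system of $s\times s$ matrix units. Decomposing both algebras with respect to these, we see that the codimension of $R$ is divisible by $s^2$. It is therefore zero. Hence $\cA_k=\varphi_*\cB$, and $\cA$ is locally free because it is flat over $\OO_K$.
\end{proof}

\section{Descent}\label{sec: descent}

\subsection{Totally ramified extensions}
We continue to assume that $K$ is complete and that $k$ is algebraically closed. Let $L/K$ be cyclic of prime degree $d$, possibly equal to $p$, and let $\sigma$ generate its Galois group. Put
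$$
\varpi=\sigma(\pi_L)-\pi_L,\qquad\nu=N_{L/K}(\varpi),\qquad w=\sigma(\pi_L)/\pi_L.
$$
Then $\sigma$ acts trivially on $\OO_L/\varpi$. The residue of $w$ is $1$ if $d=p$, and a primitive $d$-th root of unity otherwise.

The skew polynomial ring $L[z;\sigma]$ acts on $L$, with $z$ acting as $\sigma$. Put $\theta=\varpi^{-1}(z-1)$ and $\EE=\End_{\OO_K}(\OO_L)$.

\begin{Lemma}\label{lem: theta}
The elements $1,\theta,\dots,\theta^{d-1}$ map to a basis of $\EE$, both as a left and as a right $\OO_L$-module. Moreover, $z^d-1=\nu\,Q(\theta)$ for a monic polynomial $Q$ of degree $d$ with coefficients in $\OO_L$.
\end{Lemma}

\begin{proof}
We have $\theta(\pi_L^j)=(1+w+\dots+w^{j-1})\pi_L^{j-1}$, and the first factor is a unit for $1\leq j<d$. So the matrix $(\theta^i(\pi_L^j))_{0\leq i,j<d}$ is triangular modulo $\pi_L$, with units on the diagonal. This gives the left basis. The left and right spans agree, since $\theta a=\sigma(a)\theta+\theta(a)$ for $a\in\OO_L$.

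In particular, some monic $Q(\theta)$ of degree $d$ acts as zero. It is then a multiple of $z^d-1$, and we compare leading coefficients.
\end{proof}

\begin{Proposition}\label{prop: descent}
Let $\alpha\in\Br(X)$. If $\alpha_L$ is represented by a smooth order $\cA$ on $\cX_{\OO_L}$, then $\alpha$ is represented by a smooth order on $\cX$.
\end{Proposition}

\begin{proof}
We regard all sheaves as sheaves on $\cX$, and write $\cA_k=\cA/\pi_L=\varphi_*\cB$.

\emph{Step 1: a bimodule.} Let $A$ be an Azumaya algebra of class $\alpha$. Transport the graded ring $(A\otimes L)[z;\sigma]$ along a Morita equivalence between $A\otimes L$ and $\cA_L$. We obtain the tensor algebra $\bigoplus_{j\geq0}P_L^{\otimes j}$ of an invertible $\cA_L$-bimodule $P_L$, on which the two actions of $\OO_{X_L}$ differ by $\sigma$. The element $z^d$ gives a central global section $T_0$ that generates $P_L^{\otimes d}$.

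By Proposition \ref{prop: unique}, applied to $\cA$ and its $\sigma$-conjugate, $P_L$ extends to an invertible $\cA$-bimodule $P$. By Lemma \ref{lem: lattices}(1), $P^{\otimes d}$ is generated by $T=\pi_L^bT_0$ for some $b\in\ZZ$.

\emph{Step 2: $P/\varpi P$ has a global generator that commutes with $\cA$.} The bimodule $P/\pi_LP$ induces an automorphism of the center $\OO_{Y^{1/q}}$ over $\OO_Y$. This is the identity, since $\varphi$ is purely inseparable. So $P/\pi_LP=\cB\otimes\mathcal{N}$ for a line bundle $\mathcal{N}$ on $Y^{1/q}$. As $\mathcal{N}^{d}$ is trivial, so is $\mathcal{N}$. This gives a commuting generator modulo $\pi_L$.

Suppose that we have one modulo $\pi_L^j$, where $\pi_L^{j+1}$ divides $\varpi$. Taking commutators with a local lift modulo $\pi_L^{j+1}$, and dividing by $\pi_L^j$, gives a $k$-linear derivation of $\cB$. Another lift changes it by an inner derivation. Its restriction to the center is therefore a global vector field on the K3 surface $Y^{1/q}$, which vanishes by \cite{RS76}.

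So the derivation is linear over the center, and hence locally inner. Thus commuting lifts exist locally, and they form a torsor under $\OO_{Y^{1/q}}$. Since $H^1(\OO_{Y^{1/q}})=0$, there is a global one.

\emph{Step 3: an Ore extension.} From now on, $z$ denotes a local generator of $P$ that lifts the section of Step 2, and $\theta=\varpi^{-1}(z-1)$. We have $za=\tilde\sigma(a)z$ for a local automorphism $\tilde\sigma$ of $\cA$ that extends $\sigma$ and is trivial modulo $\varpi$. Hence
$$
\theta a\,=\,\tilde\sigma(a)\theta+\varpi^{-1}(\tilde\sigma(a)-a),
$$
where the last term lies in $\cA$. The ring $\cA[\theta]$ is thus free on the powers of $\theta$, as a left and as a right $\cA$-module. Replacing $z$ by $(1+\varpi a)z$ replaces $\theta$ by $\theta+a(1+\varpi\theta)$. So these rings glue to a sheaf of $\OO_\cX$-algebras $\cT\subset\bigoplus_jP_L^{\otimes j}$.

\emph{Step 4: a central equation.} Locally $T=uz^d$ with $u\in\cA^\times$. By Lemma \ref{lem: theta},
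$$
T\,=\,u+\nu\,u\,Q(\theta).
$$
So $T$ is a global section of $\cT$, and its image in $\cT/\nu$ lies in the center of $\cA/\nu$. Global central sections of $\cA/\nu$ are constant, by induction from the case of $\cA_k$. Thus $T\equiv c$ modulo $\nu$ for some $c\in\OO_L^\times$.

The relation $zT=w^bTz$ now gives $\sigma(c)\equiv w^bc$ modulo $\nu$, and hence $w^b\equiv1$ modulo $\varpi$. If $d\nmid b$, then $w^b-1$ has the same valuation as $w-1=\varpi/\pi_L$, which is impossible. So $d\mid b$. Multiplying $T$ by a unit, we may assume that $T\in K^\times T_0$, so that $T$ is central.

Then $c$ commutes with $\theta$ modulo $\nu$, and so is central in $\EE/\nu$. We may therefore take $c\in\OO_K^\times$. The global section $(T-c)/\nu$ of $\cT$ is central, and has degree $d$ in $\theta$ with invertible leading coefficient. Let $\cC$ be the quotient of $\cT$ by this section. Locally, it is a free right $\cA$-module on $1,\theta,\dots,\theta^{d-1}$.

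\emph{Step 5: $\cC$ is a smooth order.} Left multiplication by $\cC$ and right multiplication by $\OO_L$ define a homomorphism
$$
\rho\,:\,\cC\otimes_{\OO_K}\OO_L\,\to\,\cEnd_\cA(\cC).
$$
Both sides are locally free of the same rank. To see that $\rho$ is an isomorphism, it suffices to show that $\cC$ induces all endomorphisms of the right $\cA_k$-module $\bar\cC=\cC/\cC\pi_L$.

Locally $\bar\cC=W\otimes_k\cA_k$, where $W=\bigoplus_{j<d}\theta^jk$. By Lemma \ref{lem: theta}, we have $W\cong\EE/\EE\pi_L$ as left $\OO_L$-modules. The latter is the simple module over $\EE/\pi\cong\mathrm{M}_d(k)$. So $\pi_L$ acts on $W$ as a nilpotent operator of exact order $d$, and it preserves the flag given by the degree in $\theta$. Hence $\pi_L^{d-1}$ kills $\theta^j$ for $j<d-1$, and sends $\theta^{d-1}$ to a non-zero multiple of $1$.

Left multiplication by $\pi_L^{d-1}\theta^i$ is therefore a linear form $\lambda_i:\bar\cC\to\cA_k$. It kills $\theta^j$ if $i+j<d-1$, and sends $\theta^j$ to a unit if $i+j=d-1$. So $\lambda_0,\dots,\lambda_{d-1}$ is a basis of the dual module. The operators $\theta^ja\lambda_i$ with $a\in\cA_k$ then span all endomorphisms of $\bar\cC$, as required.

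It follows that $\cC_K$ is Azumaya and that $\cC_k\cong\cEnd_{\cA_k}(\bar\cC)$. So $\cC$ is a smooth order, whose class agrees with $\alpha$ over $L$.

Finally, $\Br(X)\to\Br(X_L)$ is injective by the Hochschild--Serre spectral sequence. Indeed, $\Br(K)=0$, and $H^1(L/K,\Pic(X_L))=0$ because $\Pic(X_L)\subseteq\Pic(Y)$ is torsion-free with trivial action. Thus $\cC$ represents $\alpha$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Part (2) follows from Proposition \ref{prop: unique}. For (1), suppose first that $K$ is complete and that $k$ is algebraically closed. Proposition \ref{prop: potential} gives a smooth order over a finite Galois extension. Its Galois group is solvable, so repeated use of Proposition \ref{prop: descent} gives a smooth order over $K$.

In general, we apply this over the completion of $K^{\rm nr}$. Let $A$ be an Azumaya algebra of class $\alpha$. The resulting order, together with a Morita equivalence between its generic fiber and $A$, is defined over a finitely generated $\OO_{K^{\rm nr}}$-algebra. By Greenberg's approximation theorem \cite{Gre66}, we may specialize these data to $\OO_{K^{\rm nr}}$ without changing the special fiber. So $\alpha_L$ is represented by a smooth order $\cA$, for a finite unramified Galois extension $L/K$. Let $G$ be its Galois group.

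Transport the skew group algebra $(A\otimes L)\rtimes G=A\otimes\End_K(L)$ along the Morita equivalence. We obtain a $G$-graded Azumaya algebra $\bigoplus_\sigma P_{\sigma,L}$ of class $\alpha$ on $X$, with $P_{1,L}=\cA_L$. By Proposition \ref{prop: unique}, the summands extend to invertible $\cA$-bimodules $P_\sigma$ with $P_1=\cA$. By Lemma \ref{lem: lattices}(1),
$$
P_\sigma P_\tau\,=\,\pi^{b(\sigma,\tau)}P_{\sigma\tau}
$$
for a $2$-cocycle $b$ with values in $\ZZ$.

Rescaling the product by $\pi^{-b}$ turns $\cC=\bigoplus_\sigma P_\sigma$ into an algebra. By the product formula for crossed products, its generic fiber has class $\alpha+\gamma$, where $\gamma\in\Br(K)$ is defined by the cocycle $\pi^{-b}$.

The map $\cC\otimes_{\OO_K}\OO_L\to\cEnd_\cA(\cC)$ is an isomorphism. Indeed, the idempotents of $\OO_L\otimes_{\OO_K}\OO_L$ act as the projections onto the summands, and $P_\sigma=\mathcal{H}om_\cA(P_\tau,P_{\sigma\tau})$. So $\cC$ becomes a smooth order over $\OO_L$. The identification of the center of its special fiber with a Frobenius cover is unique, and hence descends to $k$. Thus $\cC$ is a smooth order.
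\end{proof}

\section{The criterion and the ramification bound}

\begin{proof}[Proof of Theorem \ref{thm: NOS}]
Every class in $\Br(K)$ is split by a finite unramified extension. So by Theorem \ref{thm: main}, condition (1) holds if and only if $X$ has good reduction over such an extension. By \cite[Theorem 1.1]{CLL19}, this is equivalent to (2) and to (3).

In the same way, some $(X,\alpha+\gamma)$ has good reduction over $K$ if and only if $X$ does. By the main theorem of \cite{CLL19}, this is equivalent to the stated isomorphism.
\end{proof}

\begin{Proposition}\label{prop: level}
If $\alpha\in\Br(X)$ has level $m\geq1$, then $p^{m-1}(p-1)\leq e$.
\end{Proposition}

\begin{proof}
Put $q=p^m$, and normalize the valuation by $v(\pi)=1$. By Theorem \ref{thm: main} and Proposition \ref{prop: center}, there is an $\OO_\FF$-order $\Delta$ in a division algebra of degree $q$, with $\Delta/\pi=(F^{\rm sep})^{1/q}$. Choose $x\in\Delta$ whose residue has degree $q$ over $F^{\rm sep}$. Let $f=\sum_ic_iT^i$ be its reduced characteristic polynomial.

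Since $\Delta/\pi$ is commutative, the operator $[x,-]$ on $\Delta$ is divisible by $\pi$. Its eigenvalues are the differences of the roots of $f$, so these have valuation at least $1$. Writing $f(x+T)=\sum_ja_jT^j$, we find that $v(a_j)\geq q-j$.

On the other hand,
$$
a_j\,=\,\sum_{i\geq j}\binom{i}{j}c_i\,x^{i-j},\qquad c_q=1,
$$
and $1,x,\dots,x^{q-1}$ are linearly independent modulo $\pi$. So $v(a_j)\leq v\big(\binom{q}{j}\big)$ for $j\geq1$. Taking $j=q/p$ gives $q-q/p\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bound}]
By Proposition \ref{prop: level}, every $\alpha\in\Br(X)$ has level at most $m$. So its index over $\FF$ divides $p^m$, and $p^m\alpha$ has level $0$. By Theorem \ref{thm: main}, some $p^m\alpha+\gamma$ is represented by an Azumaya algebra on $\cX$. If $k$ is finite, such an algebra is trivial at every point of $X(K)=\cX(\OO_K)$, because $\Br(\OO_K)=0$.
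\end{proof}

\begin{Remark}\label{rem: sharp}
Equality in Proposition \ref{prop: level} occurs for all $p$ and $m$. Let $k$ be algebraically closed, let $q=p^m$, and let $K=W(k)[1/p,\zeta_q]$. Let $\cX$ be the canonical lift of an ordinary K3 surface $Y$.

By \cite[Theorem C]{Tae20}, the Galois module $\Het{2}(X_{\Kb},\ZZ_p)$ is a sum of Tate twists, so that the action modulo $q$ is trivial. As $K$ has cohomological dimension one, every class in $\Het{2}(X_{\Kb},\mu_q)$ is defined over $K$.

By the theory of Bloch and Kato \cite[\S\S8--9]{BK86}, this group surjects onto $H^0(Y,W_m\Omega^2_{\log})\cong\ZZ/q$, by a map that is computed at the geometric generic point of $Y$. A preimage of a generator gives a class in $\Br(X)$ that has order $q$ over $\FF$. This class has level $m$, and $p^{m-1}$ times it does not lie in $\Br(\cX)+\Br(K)$. So Theorem \ref{thm: bound} is optimal as well.
\end{Remark}

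\section{Moduli spaces of twisted sheaves}

\begin{proof}[Proof of Theorem \ref{thm: moduli}]
After enlarging $K$, we may assume that $\Pic(X)=\Pic(X_{\Kb})$ and that $X$ has a smooth model $\cX$. By \cite[Proposition 4.5]{LM18}, we may choose $\cX$ such that the specialization of $H$ is big and nef. Let $\cA$ be a smooth order representing $\alpha$, with $\cA_k=\varphi_*\cB$.

We regard twisted sheaves as $\cA_K$-modules. Fixing the Mukai vector then amounts to fixing the invariants $\xi=(\rk,c_1,\chi)$ of the underlying sheaf, and these make sense on both fibers. On the special fiber, $\chi_\cB(E,E)$ is a quadratic form in $\xi(E)$, by Riemann--Roch. It takes the value $2-2n$ at our $\xi$, since coherent $\cA$-modules are perfect and Euler characteristics are constant in families.

\emph{Step 1: this form is even.} Passing from a torsion-free $E$ to $E^{\vee\vee}$ changes the value by an even number, so let $E$ be locally free. By Serre duality, it suffices to see that the trace pairing on $H^1(\cEnd_\cB(E))$ is alternating. The form $\mathrm{tr}(a)\mathrm{tr}(b)-\mathrm{tr}(ab)$ is the polarization of a quadratic form, namely the second coefficient of the reduced characteristic polynomial. It therefore induces an alternating pairing on $H^1$. Its first term contributes nothing, as $H^1(\OO_{Y^{1/q}})=0$.

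\emph{Step 2: stability on the special fiber.} A slope semistable twisted sheaf $G$ of rank $r$ on $Y^{1/q}$ satisfies $\chi(G,G)\leq2\dim\End(G)\leq2r^2$, which is Bogomolov's inequality. As in \cite[\S4.C]{HL10}, the walls for $\xi$ are therefore locally finite in the positive cone of $Y$. Choose an ample class $H_0$ on $Y$ that lies on no wall, and is so close to the ray of $H$ that its projection $H'$ lies in the chamber of $H$. On both fibers, define stability by the lexicographic order on $(\mu,\chi/\rk)$. On the generic fiber this gives $M$.

Suppose that some $\cB$-module with invariants $\xi$ is strictly semistable. Since $H_0$ lies on no wall, it has a submodule with invariants $t\xi$ for a rational number $0<t<1$. By Step 1, $t^2(n-1)$ is an integer. This is impossible, since $n-1$ is square-free. So all semistable modules are stable. They form a moduli space $M_0$ of finite type over $k$ by \cite{Lie07}.

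\emph{Step 3: properness.} Consider the algebraic space of simple $\cA$-modules, which is locally of finite type over $\OO_K$. Its subset $U=M\cup M_0$ is constructible. It is stable under generization, because destabilizing submodules specialize. So $U$ is open and of finite type. It is separated, because a non-zero map between stable modules with the same invariants is an isomorphism. Let $\mathcal{M}$ be the closure of $M$ in $U$.

Let $E$ be a point of $M$ over a complete discretely valued extension of $K$ with algebraically closed residue field. Apply Lemma \ref{lem: langton} to $E^{\vee\vee}$, and intersect the resulting extension with $E$. This extends $E$ to a flat module whose special fiber is torsion-free and slope semistable. Now run the proof of that lemma again, using $\chi/\rk$ on submodules of slope $\mu(E)$. We obtain an extension whose special fiber is semistable, and so lies in $M_0$. Since $M$ is proper over $K$, the valuative criterion shows that $\mathcal{M}$ is proper over $\OO_K$.

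\emph{Step 4: smoothness.} Let $E_0$ be a closed point of $M_0$. Then $\Ext^2_\cB(E_0,E_0)=k$, and so $\Ext^1_\cB(E_0,E_0)$ has dimension $2n$. If $E_0$ lies on $\mathcal{M}$, the completed local ring of $\mathcal{M}$ at $E_0$ is therefore a quotient of $\OO_K[[x_1,\dots,x_{2n}]]$. It has dimension $2n+1$, so it is the whole power series ring. Thus $\mathcal{M}$ is a smooth and proper model of $M$.
\end{proof}

\begin{thebibliography}{BGR84}

\bibitem[ANP]{ANP} E.~Ambrosi, R.~Newton, M.~Pagano, \emph{Wild Brauer classes via prismatic cohomology}, arXiv:2509.22025.

\bibitem[AG60]{AG60} M.~Auslander, O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BM14]{BM14} A.~Bayer, E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BeK08]{BeK08} R.~Bezrukavnikov, D.~Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).

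\bibitem[BK86]{BK86} S.~Bloch, K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem[BGR84]{BGR84} S.~Bosch, U.~G\"untzer, R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BY23]{BY23} D.~Bragg, Z.~Yang, \emph{Twisted derived equivalences and isogenies between K3 surfaces in positive characteristic}, Algebra Number Theory 17 (2023).

\bibitem[BN23]{BN23} M.~Bright, R.~Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. 234 (2023).

\bibitem[CLL19]{CLL19} B.~Chiarellotto, C.~Lazda, C.~Liedtke, \emph{A N\'eron--Ogg--Shafarevich criterion for K3 surfaces}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[DvH]{DvH} M.~D'Addezio, P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[Epp73]{Epp73} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).

\bibitem[Gre66]{Gre66} M.~Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).

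\bibitem[HL10]{HL10} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[HS05]{HS05} D.~Huybrechts, P.~Stellari, \emph{Equivalences of twisted K3 surfaces}, Math. Ann. 332 (2005).

\bibitem[Kat89]{Kat89} K.~Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. 83 (1989).

\bibitem[Knu71]{Knu71} D.~Knutson, \emph{Algebraic spaces}, Lecture Notes in Math. 203, Springer, 1971.

\bibitem[Lan75]{Lan75} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Lie07]{Lie07} M.~Lieblich, \emph{Moduli of twisted sheaves}, Duke Math. J. 138 (2007).

\bibitem[LM18]{LM18} C.~Liedtke, Y.~Matsumoto, \emph{Good reduction of K3 surfaces}, Compos. Math. 154 (2018).

\bibitem[Mat15]{Mat15} Y.~Matsumoto, \emph{Good reduction criterion for K3 surfaces}, Math. Z. 279 (2015).

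\bibitem[Muk87]{Muk87} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties, Tata Inst. Fund. Res., 1987.

\bibitem[Pag]{Pag} M.~Pagano, \emph{The role of primes of good reduction in the Brauer--Manin obstruction}, arXiv:2307.16030.

\bibitem[RS76]{RS76} A.~Rudakov, I.~Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).

\bibitem[Tae20]{Tae20} L.~Taelman, \emph{Ordinary K3 surfaces over a finite field}, J. Reine Angew. Math. 761 (2020).

\bibitem[Yos06]{Yos06} K.~Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. 45 (2006).

\end{thebibliography}

\end{document}
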